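# From Prime Powers To Primes And Back: Dichotomy For #CSP Modulo Powers Of Two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider counting constraint satisfaction problems over arbitrary finite domains, modulo an arbitrary integer. We show that every such problem is equivalent to a finite, computable collection of problems with constants modulo primes. In the other direction, every problem modulo a power of a prime $p$ is equivalent to counting homomorphisms to a fixed undirected graph modulo a power of $p$. We then prove a dichotomy theorem for every power of two. For each finite relational structure $H$ and each $k\ge1$, counting homomorphisms to $H$ modulo $2^k$ is either $\oplus\mathrm P$-hard or in $\mathrm{FP}^{\mathrm{NP}}$. The criterion is decidable, and it is stated in terms of involutions of third powers of structures. The proof goes through a collapse theorem for sets of solutions.

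## 1 Introduction

Counting problems are usually classified in one of three frameworks: graph homomorphisms, counting constraint satisfaction problems (#CSP), and Holant problems. Cai, Huang and Lu [6] obtained their dichotomy for Holant$^c$ by passing between these frameworks and by making use of constants. For exact counting the program has since gone very far. There are dichotomies for #CSP on every finite domain [2, 8], also with complex weights [5], and for all complex Boolean Holant problems [17].

Counting modulo an integer is much less understood. It has algorithms of its own, such as those of Valiant [21, 22], and polynomial interpolation is not available. The Boolean domain was classified by Faben [9], and with weights by Guo, Huang, Lu and Xia [15]. Bulatov and Kazeminia [3] classified graph homomorphisms modulo a prime, proving a conjecture of Faben and Jerrum [10]. They left prime powers open, even for graphs. For general structures modulo a prime there are partial results, for example on three-element and conservative domains [4, 16].

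We briefly describe the setting. Fix a finite relational structure $H$. An instance is a structure $J$ of the same signature. Its elements are the variables and its tuples are the constraints. The problem $\#_m\mathrm{CSP}(H)$ is to compute the number of homomorphisms from $J$ to $H$ modulo $m$. We write $H^c$ for $H$ with all constants available.

Our first result (Section 3) is a collapse theorem. It concerns one congruence, which compares an instance with three copies of it glued along a path. Suppose a nonempty set of solutions satisfies this congruence under all gluings and has no symmetry of order two. Then it consists of a single solution. The proof for graphs in [3] rests on a structure theorem for automorphisms of direct products, and that theorem fails for general structures [16]. We replace it by a decomposition into *blocks*, found by a synchronization argument, and by a spectral analysis of minimal blocks.

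Our second result (Section 4) holds for every prime $p$. We show that $\#_{p^k}\mathrm{CSP}(H)$ is equivalent to the problems $\#_p\mathrm{CSP}(U^c)$, where $U$ ranges over an explicit finite family of substructures of $H$. We also go back, and show that each of these collections is equivalent to a graph homomorphism problem modulo a power of $p$. Hence three classification problems are the same: #CSP modulo all integers, #CSP with constants modulo primes, and graph homomorphisms modulo prime powers.

Our third and main result (Theorem 5.3) is a decidable dichotomy for $\#_{2^k}\mathrm{CSP}(H)$, for all $H$ and all $k$. Unless the polynomial hierarchy collapses, it determines exactly which of these problems are $\oplus\mathrm P$-hard. In particular it does so for all graphs.

The dichotomy falls short of a complete solution in two ways. First, we do not classify the problems modulo odd primes. Second, our algorithm uses an NP oracle, as did the first dichotomy for weighted Eulerian orientations [19], where the oracle was later removed [14]. We use the oracle only modulo 2. The passage to $2^k$ is an ordinary polynomial-time reduction.

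Several ideas come from earlier work.

- Cancellation by automorphisms and the simulation of constants are from [3, 10], and the counting arguments behind them go back to Lovász [18].
- Kazeminia and Bulatov [16] proposed to alternate cancellation with a decision algorithm.
- A criterion stated through a power of the structure was first used by Dyer and Richerby [8].
- Lemma 3.3 adapts Friedman's equal-weight argument for road coloring [12].
- Lemma 4.1 is in the spirit of the proof that $\mathrm{Mod}_{p^k}\mathrm P=\mathrm{Mod}_p\mathrm P$ [1].
- The encoding in Theorem 4.3 is in the spirit of Feder and Vardi [11].

## 2 Preliminaries

All structures are finite and have a finite relational signature. We write $\hom(J,H)$ for the number of homomorphisms from $J$ to $H$, and $\mathrm{inj}(J,H)$ for the number of injective ones. The structure $H^c$ is $H$ with a unary relation $\{a\}$ added for each $a\in H$. A variable constrained by such a relation is *pinned*. Reductions are polynomial-time Turing reductions. A finite collection of problems is treated as one problem, whose input names a member.

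For a partition $\pi$ of $J$, the quotient $J/\pi$ identifies the elements in each part. Every homomorphism factors uniquely through a quotient, so

$$\hom(J,H)=\sum_\pi \mathrm{inj}(J/\pi,H).\tag{1}$$

We often use Möbius inversion over the partitions $\pi$ of a subset $T\subseteq J$. It expresses the number of maps of a given kind that are injective on $T$ as an integer combination of the numbers of such maps that are constant on the parts of $\pi$. The coefficients depend only on $\pi$.

An *involution* is an automorphism of order two. Replacing $H$ by the substructure induced on the fixed points of an involution does not change any $\hom(J,H)$ modulo 2. Repeating this gives a structure $H^*$, possibly empty, whose automorphism group has odd order.

For subsets $L,R\subseteq J$, let $N_H(J,L,R)$ be the number of triples of homomorphisms $\sigma_1,\sigma_2,\sigma_3:J\to H$ such that $\sigma_1=\sigma_2$ on $L$ and $\sigma_2=\sigma_3$ on $R$.

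**Definition 2.1.** A structure $H$ is *foldable* if, for all $J$, $L$ and $R$,

$$N_H(J,L,R)\equiv\hom(J,H)\pmod 2 .$$

Both sides are unchanged modulo 2 when we pass to the fixed points of an involution. So this passage preserves foldability.

Foldability has a finite test. Let $H^\sharp$ be $H^3$ with two new unary relations, $L=\{x_1=x_2\}$ and $R=\{x_2=x_3\}$. Let $H^\flat$ be $H$ with $L=R=H$. The two sides of the congruence count homomorphisms from $(J,L,R)$ to $H^\sharp$ and to $H^\flat$. Theorem A.1 in the Appendix therefore gives the following.

**Proposition 2.2.** *$H$ is foldable if and only if $(H^\sharp)^*\cong(H^\flat)^*$.*

**Lemma 2.3.** *If $H$ is foldable and $|\mathrm{Aut}\,H|$ is odd, then $H^c$ is foldable.*

*Proof.* Take an instance with pins. If some variable is pinned to two values, both counts are zero. Otherwise add a copy of $H$, identify each pinned variable with its value, and put the copy into both $L$ and $R$.

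Apply the congruence to the quotients by all partitions of the copy. By Möbius inversion, it also holds when we count only maps that are injective on the copy. Such a map restricts to an automorphism of $H$. So each side is now $|\mathrm{Aut}\,H|$ times the corresponding pinned count. ∎

## 3 Collapse Theorem for Solution Spaces

Fix a finite set $V$ of *types*. A *space* is a nonempty finite set with an equivalence relation $\sim_v$ for each $v\in V$. The example to keep in mind is the set of solutions of an instance with variable set $V$, where $\sigma\sim_v\tau$ means $\sigma(v)=\tau(v)$.

Products of spaces and nonempty subsets of spaces are spaces. A *network* is any structure with binary relations indexed by $V$, and its elements are called nodes. A network $J$ may have a tuple of $n\ge1$ marked nodes, with repetitions allowed. For $x\in X^n$, let $Z_X(J;x)$ count the homomorphisms $J\to X$ that send the marked tuple to $x$. Constant maps are homomorphisms, so this number is positive when $x$ is constant.

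**Theorem 3.1.** *A foldable space whose automorphism group has odd order has exactly one point.*

We first introduce blocks. Then we study spaces with no proper blocks, and finally we prove the theorem.

A nonempty subset $K\subseteq X$ is a *block* if for every marked network $J$ there is a $\rho>0$ with

$$Z_X(J;x)=\rho\,Z_K(J;x)\qquad\text{for all }x\in K^n.$$

It is *proper* if $1<|K|<|X|$. A block of a block is a block.

**Lemma 3.2.** *Let $K$ be a block of $X$, and let $s\in K$.*

1. *Every automorphism of $K$ extends to an automorphism of $X$.*
2. *There is an automorphism $\Psi$ of $X\times K$ with $\Psi(k,s)=(s,k)$ for all $k\in K$.*

*Proof.* Let the tuple $x$ list the elements of $K$, and let $\bar s=(s,\dots,s)$. For $\alpha\in\mathrm{Aut}\,K$ and every marked network $J$, the definition gives

$$Z_X(J;x)=Z_X(J;\alpha x),\qquad Z_X(J;x)\,Z_K(J;\bar s)=Z_X(J;\bar s)\,Z_K(J;x).$$

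Both claims follow from Lovász's theorem (Theorem A.1). ∎

Blocks arise from isomorphisms that mix the factors of a product. Let $\Phi:X\times Y\to X\times Y'$ be an isomorphism of spaces. For $y\in Y$, let $\Phi_y(x)$ be the first coordinate of $\Phi(x,y)$. The maps $\Phi_y$ and $(\Phi^{-1})_{y'}$ are the *moves* of $\Phi$. A *word* is a composition of moves.

**Lemma 3.3.** *If some move is not injective and no word is constant, then $X$ has a proper block.*

*Proof.* Let $e$ be a word whose image is as small as possible. After taking a power, we may assume $e^2=e$. Every word is injective on $e(X)$. As $e$ is neither injective nor constant, it has a fiber $K=e^{-1}(b)$ with $1<|K|<|X|$, and $e(b)=b$. We show that $K$ is a block.

Fix a marked network $J$. Let $\Omega$ be the set of homomorphisms $J\to X$, and let $\Omega_K$ be the set of those with image in $K$. The *boundary* of a homomorphism is its value on the marked tuple.

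A homomorphism $\tau:J\to Y$ defines a map $\Phi_\tau:\Omega\to\Omega$, by applying $\Phi_{\tau(t)}$ at each node $t$. We call these maps, and the corresponding maps for $\Phi^{-1}$, *steps*. Taking each $\tau$ constant shows that $e$ acts on $\Omega$ as a composition of steps. A step can be undone at any one element of $\Omega$: if $\Phi(\sigma,\tau)=(\sigma',\tau')$, then $(\Phi^{-1})_{\tau'}\sigma'=\sigma$.

Let $\mathcal C$ be the family of sets $w^{-1}(\Omega_K)$, where $w$ is a composition of steps, possibly empty. For $x$ with $Z_X(J;x)>0$, let $\mu_x$ be the uniform distribution on the homomorphisms with boundary $x$. Put $m(x)=\max_{C\in\mathcal C}\mu_x(C)$.

Suppose that $Z_Y(J;y)>0$ and $\Phi(x,y)=(x',y')$. Then $\Phi$ is a bijection from the pairs with boundary $(x,y)$ to the pairs with boundary $(x',y')$. Hence

$$\mu_{x'}(C)=\operatorname*{avg}_{\tau}\ \mu_x(\Phi_\tau^{-1}C),$$

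where $\tau$ ranges over the homomorphisms with boundary $y$. So $m(x')\le m(x)$, and by symmetry $m(x')=m(x)$. Moreover, if $C$ attains $m(x')$, then every $\Phi_\tau^{-1}C$ in this average attains $m(x)$. The same two conclusions follow for any composition of steps that takes boundary $x$ to boundary $x'$.

Let $\bar b=(b,\dots,b)$, and let $C=w^{-1}(\Omega_K)$ attain $m(\bar b)$, which is positive. Choose $\sigma_0\in C$ with boundary $\bar b$. Then $ew\sigma_0$ is the constant map $b$. So some composition of steps $w'$ takes this constant map back to $\sigma_0$.

At each node, $eww'$ is a word that fixes $b$ and is injective on $e(X)$. It follows that $(w'e)^{-1}(C)=\Omega_K$.

Now let $x\in K^n$ with $Z_X(J;x)>0$. The composition $w'e$ takes boundary $x$ to boundary $\bar b$. Therefore $\mu_x(\Omega_K)=m(\bar b)$, that is, $Z_K(J;x)=m(\bar b)Z_X(J;x)$. This also holds when $Z_X(J;x)=0$. ∎

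We next need functions that every isomorphism of products must respect. A *natural weight* of arity $n$ assigns to every space $X$ a function $M_X:X^n\to\mathbb R_{\ge0}$, subject to three conditions:

- it is positive on constant tuples;
- it is invariant under isomorphisms;
- $M_{X\times Y}=M_X\otimes M_Y$.

The counts $Z_X(J;\cdot)$ are natural weights. The class is closed under products, summing out a variable, identifying or permuting variables, and adding dummy variables. It is also closed under raising the nonzero values to any real power, and in particular under taking the indicator of the support.

A *natural equivalence* is a natural $0/1$ weight that is an equivalence relation on every space. Each $\sim_v$ is one. A *kernel* is a binary natural weight that is symmetric and positive semidefinite on every space. The connected components of the support of a kernel form a natural equivalence, since the support has a loop at every point.

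**Lemma 3.4.** *Let $K$ be a space with no proper block and with $|\mathrm{Aut}\,K|$ odd. Let $v$ be a type such that $\sim_v$ is not the full relation on $K$. Then there is a kernel $G$ such that $G_K$ has connected support, has rank at least two, and depends only on the $\sim_v$-classes of its arguments.*

*Proof.* Suppose there is no such kernel. Choose a natural equivalence $\kappa$ such that $\kappa_K$ contains $\sim_v$, is not full, and is maximal with these properties. Let $Q=K/\kappa_K$, and write $[y]$ for the class of $y$.

Let $M(y,z)$ be a natural weight, where $z$ is a tuple. Let $M'(y,z)$ be its sum over the $\kappa$-class of $y$. Then $\sum_zM'(y,z)M'(y',z)$ is a kernel. By maximality, its components on $K$ are either the classes of $\kappa_K$ or all of $K$. In the second case it has rank one, by our assumption. So on $K$ we have the following alternative.

> **(D)** Either $z$ *determines* $[y]$, meaning that for each $z$ at most one class has $M'(y,z)>0$. Or $[y]$ is *free*, meaning that $M'(y,z)=a([y])\,b(z)$ with $a>0$.

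Summing a natural weight over the class of each variable gives a function on $Q^n$, which we call a *weight on $Q$*. Class sizes and their reciprocals are natural. So the weights on $Q$ have the closure properties listed above, and they satisfy (D).

Let $\mathcal R$ be the family of their supports. Each member of $\mathcal R$ contains all constant tuples. A *basis* of $R\in\mathcal R$ is a maximal set of coordinates on which the projection of $R$ is a full power of $Q$. By (D), a basis determines all the other coordinates. Also by (D), a weight with full support is a product of unary functions, each proportional to a marginal.

*Case 1: every unary weight on $Q$ is constant.*

By summing down to a basis, we see that every weight on $Q$ is constant on its support.

Let $F\subseteq Q^Q$ be the smallest member of $\mathcal R$, with coordinates indexed by $Q$, that contains the identity map. Every $f\in F$ preserves every $R\in\mathcal R$. Indeed, for $r\in R$ the set $\{f:f(r)\in R\}$ is in $\mathcal R$ and contains the identity. In particular, $F$ is closed under composition.

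As $F$ contains the identity and the constant maps, a basis of $F$ has at least two elements. Choose $f\in F$ that exchanges two basis elements and fixes the other basis elements. Then $f^2\in F$ agrees with the identity on the basis, so $f^2$ is the identity.

This permutation $f$ preserves every weight on $Q$, including those obtained from $Z_K(J;\cdot)$. Apply Theorem A.1 to $K$ with its classes as unary relations. We get an automorphism of $K$ that induces $f$. It has even order, a contradiction.

*Case 2: some unary weight $a$ on $Q$ is not constant.*

We first show that every $R\in\mathcal R$ is defined by equalities between coordinates. Let a coordinate be the function $\varphi$ of a basis. By (D), for each of its arguments, $\varphi$ is either independent of that argument or bijective in it.

Suppose that $\varphi$ depends on two arguments, and fix the others. The weight $a\circ\varphi$ has full support, so

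$$a(\varphi(\xi_1,\xi_2))=a_1(\xi_1)\,a_2(\xi_2).$$

Every row and every column of this matrix has maximum $\max a$. So $a_1$ and $a_2$ are constant, and then so is $a$, which is false. Thus $\varphi$ depends on only one argument. Since $\varphi(\xi,\dots,\xi)=\xi$, it is a projection.

If all classes of $\kappa_K$ were singletons, every type would be equality or full on $K$. Then all permutations of $K$ would be automorphisms, which is impossible. So there is a class $X$ with $1<|X|<|K|$. We show that $X$ is a block, which is a contradiction.

**Claim.** *Suppose that $z=(z_1,\dots,z_n)$ determines $[y]$ in a natural weight, where $n\ge1$. Then $[y]=[z_1]$ for every tuple in the support with $[z_1]=\dots=[z_n]$.*

Take a counterexample with $n$ minimal, and multiply it by all the factors $\kappa(z_1,z_i)$. Constant tuples are in the support, so $n\ge2$. By minimality, no violating tuple has $z_1=z_2$.

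Sum out $z_3,\dots,z_n$. Now $[y]$ cannot be free, since that would give a violating tuple with $z_1=z_2$. So $[y]=f(z_1,z_2)$, where $f$ is defined on a reflexive relation $E\subseteq\kappa_K$. We have $f(z,z)=[z]$ for all $z$, and $f(c,d)\ne[c]=[d]$ for some $(c,d)\in E$.

Consider the $N\times N$ matrices $(f(c_i,d_j))$, where $(c_i,d_j)\in E$ for all $i,j$. They form a member of $\mathcal R$. No two entries are forced to be equal:

- to separate column $j$ from the other columns, take $d_j=d$ and let all other variables be $c$;
- to separate row $i$ from the other rows, take $c_i=c$ and let all other variables be $d$.

So all $|Q|^{N^2}$ matrices occur. But there are at most $|K|^{2N}$ of them. For large $N$ this is impossible, which proves the Claim.

Now fix a marked network $J$, and list its nodes as $t_1,\dots,t_l$. Choose a uniformly random homomorphism $J\to K$ with a given boundary $x\in X^n$. Condition on any possible values of $t_1,\dots,t_{i-1}$ that lie in $X$.

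Apply (D) to the count with $t_1,\dots,t_i$ also marked. If the class of $t_i$ is determined, then $t_i$ is mapped into $X$ with probability 1, by the Claim. If it is free, this probability is a positive constant that depends only on $J$ and $i$. So the probability that the whole image lies in $X$ is positive and independent of $x$. Hence $X$ is a block. ∎

Fix $K$, $v$ and $G$ as in Lemma 3.4. On any space, let $d(x)=\sum_yG(x,y)$, and consider the Markov operator $G(x,y)/d(x)$. Give each $G$-component the probability measure proportional to $d$. The operator is self-adjoint, its eigenvalues lie in $[0,1]$, and the eigenvalue 1 is simple on each component.

On $K$, let $\lambda\in(0,1)$ be the second largest eigenvalue, and let $W$ be its real eigenspace. Functions in $W$ have mean zero and are constant on $\sim_v$-classes. For a $G$-component $Y_0$ of a space $Y$, let $W(Y_0)$ be the $\lambda$-eigenspace on $Y_0$, which may be zero.

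The $G$-components of $Y\times K^m$ are the sets $Y_0\times K^m$. Eigenvalues multiply in a product, and $K$ has no eigenvalue strictly between $\lambda$ and 1. So the $\lambda$-eigenspace on $Y_0\times K^m$ is the orthogonal sum $W(Y_0)\oplus W^m$. We write its elements as

$$(f;\psi_1,\dots,\psi_m)=f(y)+\psi_1(k_1)+\dots+\psi_m(k_m).$$

An automorphism permutes the $G$-components, and pulling back by it is an isometry between these eigenspaces.

**Lemma 3.5.** *Let $\Phi$ be an automorphism of $K\times Y$, and let $y\in Y$. If $\psi\circ\Phi_y$ is nonconstant for every nonzero $\psi\in W$, then $\Phi_y$ is bijective. In particular, $\Phi_y$ is bijective if $\Phi_{y'}$ is bijective for some $y'\sim_vy$.*

*Proof.* Let $Y_0$ be the $G$-component of $y$. Then $\Phi$ restricts to an isomorphism $K\times Y_0\to K\times Y_1$, for some $G$-component $Y_1$. There is a linear map $A:W\to W$ such that, for every $y_0\in Y_0$,

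$$\psi\circ\Phi_{y_0}=A\psi+\text{constant}.$$

The hypothesis says that $A$ is invertible. Since the pull-back is an isometry, the corresponding map for $\Phi^{-1}$ is the adjoint $A^{\mathsf T}$.

So every word of the restricted isomorphism pulls back a nonzero $\psi$ to a nonconstant function. No word is constant, and $K$ has no proper block. By Lemma 3.3, every move is injective.

For the last statement, note that $\Phi_y(x)\sim_v\Phi_{y'}(x)$ for all $x$. Hence $\psi\circ\Phi_y=\psi\circ\Phi_{y'}$. ∎

**Proof of Theorem 3.1.** Suppose that $H$ is foldable, $|\mathrm{Aut}\,H|$ is odd, and $|H|>1$. Let $K$ be a minimal block of $H$ with more than one point. It may be $H$ itself. Then $K$ has no proper block, and $|\mathrm{Aut}\,K|$ is odd by Lemma 3.2.

Let $V_1$ be the set of types that are not full on $K$. The $V_1$-connected components of $K$ are blocks of $K$. Indeed, the other types impose no condition in $K$, and the nodes not $V_1$-connected to a marked node contribute only a constant factor. These components cannot all be singletons, since then every permutation of $K$ would be an automorphism. So $K$ is $V_1$-connected, and $V_1\neq\emptyset$.

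Let $C$ be the $V_1$-connected component of $H$ that contains $K$, and fix $s\in K$. The *label* of $h\in C$ is its class under $\bigcap_{w\notin V_1}\sim_w$. The automorphism $\Psi$ of Lemma 3.2 fixes $(s,s)$, so it restricts to an automorphism of $C\times K$.

*Step 1: a projection of $C$ onto $K$.* Let $r(h)$ be the $K$-coordinate of $\Psi(h,s)$. Then $r:C\to K$ is a homomorphism, and it is the identity on $K$. For $h'\in C$, define

$$\theta_{h'}(k')=r\big(\mathrm{pr}_C\,\Psi^{-1}(h',k')\big).$$

This is a move, with parameter $(h',s)$, of an automorphism of $K\times(C\times K)$. That automorphism applies $\Psi^{-1}$ to $C$ and the first copy of $K$, applies $\Psi$ to $C$ and the second copy, and then exchanges the two copies.

The map $\theta_s$ is the identity, and $C$ is $V_1$-connected. Applying Lemma 3.5 for each $v\in V_1$, we see that every $\theta_{h'}$ is bijective. So $(h',k')\mapsto(h',\theta_{h'}(k'))$ is an automorphism of $C\times K$. Composing it with $\Psi$ gives an automorphism $\Lambda$ of $C\times K$ with

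$$\Lambda(s,s)=(s,s),\qquad \mathrm{pr}_K\,\Lambda(h,k)=r(h).$$

*Step 2: divisibility.* A *rooted network* is a $V_1$-connected network with a root node and with a label prescribed at every node. Let $\Sigma_C$ be the set of its homomorphisms to $C$ that respect the labels and send the root to $s$. Let $\Sigma_K$ be the set of its homomorphisms to $K$ that send the root to $s$. Put $z_C(J)=|\Sigma_C|$ and $z_K(J)=|\Sigma_K|$. We claim that $z_K(J)$ divides $z_C(J)$.

The types outside $V_1$ are full on $K$. So $\Lambda$ permutes the sets $(\text{label class})\times K$. It therefore maps $\Sigma_C\times\Sigma_K$ bijectively onto $\Sigma'_C\times\Sigma_K$, where $\Sigma'_C$ is defined with the permuted labels. Comparing second coordinates gives, for every $\tau\in\Sigma_K$,

$$|\{\sigma\in\Sigma_C:r\sigma=\tau\}|\cdot|\Sigma_K|=|\Sigma'_C|.$$

So $\Sigma_C$ splits into $|\Sigma_K|$ parts of equal size, as claimed.

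*Step 3: a group of even order.* Let $J$ be a rooted network, and let $L$ and $R$ contain its root. Let $J'$ consist of three copies of $J$, with the first two glued along $L$ and the last two glued along $R$. This is again a rooted network.

Pinning the root to $s$ confines any homomorphism $J\to H$ to $C$. Labels can be enforced by edges to pinned nodes. So Lemma 2.3 gives $z_C(J')\equiv z_C(J)\pmod2$. If $z_C(J)$ is odd, then $z_C(J')$ is odd, and so $z_K(J')$ is odd by Step 2. In all cases,

$$z_C(J)\,z_K(J')\equiv z_C(J)\pmod 2.\tag{2}$$

Now take the network $T=C\times K^3$, with root $(s,s,s,s)$. Give $(h,k_1,k_2,k_3)$ the label of $h$. Let $L=\{k_1=k_2\}$ and $R=\{k_2=k_3\}$.

Apply (2) to a quotient $T/\pi$. The left side counts the homomorphisms $T\to T$ that fix the root, preserve labels, map $L$ into $L$ and $R$ into $R$, and are constant on the parts of $\pi$. The right side counts the homomorphisms $T\to C$ that send the root to $s$, respect labels, and are constant on the parts of $\pi$. If $\pi$ merges different labels, both counts are zero.

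By Möbius inversion, the numbers of injective maps of the two kinds are congruent modulo 2. There is no injective map $T\to C$. We conclude that the group $\mathfrak G$ of automorphisms of $T$ that preserve the root, the labels, $L$ and $R$ has **even** order.

*Step 4: the action on eigenfunctions.* Fix one $v\in V_1$, with its kernel $G$ and its eigenspace $W$. Let $\Phi\in\mathfrak G$, and write $\Phi(h,k_1,k_2,k_3)=(h',k'_1,k'_2,k'_3)$. We show that for all $\psi\in W$ and $j=1,2,3$,

$$\psi(k'_j)=(A\psi)(k_j),\tag{3}$$

where $A$ is an orthogonal map that depends only on $\Phi$ and the $G$-component $C_0$ of $h$.

Let $\Phi$ map $C_0\times K^3$ onto $C_1\times K^3$, and let $\Phi^*$ be the pull-back on $\lambda$-eigenspaces. The eigenfunctions that vanish on $L$ are those of the form $(0;\psi,-\psi,0)$, and similarly for $R$. Hence

$$\Phi^*(0;\psi,-\psi,0)=(0;A\psi,-A\psi,0),\qquad \Phi^*(0;0,\psi,-\psi)=(0;0,A'\psi,-A'\psi).$$

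As $\Phi^*$ is an isometry, $A$ and $A'$ are orthogonal, and $\langle A\psi,A'\psi'\rangle=\langle\psi,\psi'\rangle$ for all $\psi,\psi'$. So $A=A'$. Passing to orthogonal complements, we can write

$$\Phi^*(0;\psi,\psi,\psi)=(3F\psi;B\psi,B\psi,B\psi),\qquad\text{so}\qquad\|\psi\|^2=3\|F\psi\|^2+\|B\psi\|^2 .$$

On the other hand, $\Phi$ restricts to an automorphism of $L\cap R\cong C\times K$. There it pulls back $(0;\psi)$ to $(F\psi;B\psi)$. Thus $\|\psi\|^2=\|F\psi\|^2+\|B\psi\|^2$. Comparing the two equations, $F=0$ and $B$ is orthogonal.

Define $\iota:K\to W$ by $\langle\iota(k),\psi\rangle=\psi(k)$, and let $S=\iota(K)$. The differences of points of $S$ span $W$. Write $x_j=\iota(k_j)$ and $\bar x=(x_1+x_2+x_3)/3$. The formulas above say that

$$\iota(k'_j)=B^{\mathsf T}\bar x+A^{\mathsf T}(x_j-\bar x).$$

Taking $x_1=x_2=x_3$ shows that $B^{\mathsf T}S=S$, and hence $BS=S$. Now take $(x_1,x_2,x_3)=(a,b,b)$ and $j=2$, and apply $B$. We get

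$$b+D(a-b)\in S\quad\text{for all }a,b\in S,\qquad\text{where }D=(I-BA^{\mathsf T})/3 .$$

Iterating gives $b+D^n(a-b)\in S$ for all $n$. Since $\|D\|\le2/3$ and $S$ is finite, $D$ is nilpotent. It is also normal, so $D=0$. Thus $A=B$, which proves (3).

*Step 5: the group has odd order.* Let $\mathfrak N$ be the set of label-preserving automorphisms of $T$ that satisfy (3), where now $A$ may also depend on $j$. It is closed under composition, so it is a group, and it contains $\mathfrak G$.

Let $U_0$ be the subgroup of $\mathfrak N$ that changes only $h$. For $j=1,2,3$, let $U_j$ be the subgroup that changes only $k_j$.

Let $\Phi\in\mathfrak N$. By (3) and Lemma 3.5, the map $k_1\mapsto k'_1$ is bijective whenever the other coordinates are fixed. So

$$\Upsilon(h,k_1,k_2,k_3)=(h,k'_1,k_2,k_3)$$

defines an element of $U_1$, and $\Phi\Upsilon^{-1}$ does not change $k_1$. Hence $\mathfrak N=\mathfrak N_1U_1$, where $\mathfrak N_1$ is the subgroup that does not change $k_1$. Repeating this for $k_2$ and $k_3$ shows that $|\mathfrak N|$ divides $|U_0||U_1||U_2||U_3|$.

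Each of $U_1,U_2,U_3$ embeds in a direct power of $\mathrm{Aut}\,K$. The group $U_0$ embeds in a direct power of the group of label-preserving automorphisms of $C$. Such an automorphism extends to $H$ by the identity outside $C$, because the types in $V_1$ do not leave $C$, and the classes of the other types are preserved.

So all four groups have odd order. Then $|\mathfrak N|$ and $|\mathfrak G|$ are odd, which contradicts Step 3. ∎

## 4 Reductions Between Prime Powers and Primes

In this section $p$ is any prime. We first show that the exponent does not matter when constants are available.

**Lemma 4.1.** *For all $H$ and $k\ge1$, we have $\#_{p^k}\mathrm{CSP}(H^c)\equiv_{\rm T}\#_p\mathrm{CSP}(H^c)$.*

*Proof.* Let $k\ge2$, and let $J$ have variables $x_1,\dots,x_n$ and $Z$ solutions. There are $Z^p-Z$ nonconstant $p$-tuples of solutions. Classify them by the first variable $x_t$ on which they disagree, and by their nonconstant tuple of values $a\in H^p$ at $x_t$.

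The tuples in one class are the solutions of an instance $J_{t,a}$. It consists of $p$ copies of $J$ that share $x_1,\dots,x_{t-1}$, with $x_t$ pinned to $a_i$ in copy $i$. Its number of solutions is invariant under cyclic rotation of $a$, and each rotation orbit has size $p$. So

$$Z=Z^p-p\sum_{t}\sum_{a}\hom(J_{t,a},H^c),$$

where $a$ ranges over representatives of the orbits.

The residue of $Z^p$ modulo $p^k$ is determined by that of $Z$ modulo $p^{k-1}$. So $O(n)$ queries modulo $p^{k-1}$ give $Z$ modulo $p^k$. The lemma follows by induction on $k$. ∎

Without constants the exponent does matter, and we now determine how. Write $U\le U'$ if there is an injective homomorphism $U\to U'$. This is a partial order on isomorphism classes.

For the finitely many nonempty $U\le H$, define integers $r_U$ and $c_U$ from the top down:

$$r_U=\mathrm{inj}(U,H)-\sum_{U<U'\le H}c_{U'}\,\mathrm{inj}(U,U'),\qquad
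c_U=\begin{cases}0&\text{if }p^k\mid r_U,\\ r_U/|\mathrm{Aut}\,U|&\text{otherwise.}\end{cases}$$

The division is exact, since $\mathrm{Aut}\,U$ acts freely on injective homomorphisms from $U$. Put

$$\mathscr T(H,p^k)=\{U: c_U\ne0\}.$$

This family is computable. If $p^k$ does not divide $|\mathrm{Aut}\,H|$, then it is just $\{H\}$.

**Theorem 4.2.** *The problem $\#_{p^k}\mathrm{CSP}(H)$ is equivalent to the collection of problems $\#_p\mathrm{CSP}(U^c)$ with $U\in\mathscr T(H,p^k)$.*

*Proof.* By construction, every nonempty structure $T$ satisfies

$$\mathrm{inj}(T,H)\equiv\sum_Uc_U\,\mathrm{inj}(T,U)\pmod{p^k}.\tag{4}$$

Summing over the quotients of an instance $J$ and using (1), we get

$$\hom(J,H)\equiv\sum_Uc_U\hom(J,U)\pmod{p^k}.$$

Together with Lemma 4.1, this reduces $\#_{p^k}\mathrm{CSP}(H)$ to the collection.

For the converse, assume an oracle for $\#_{p^k}\mathrm{CSP}(H)$. We treat the members $U$ of $\mathscr T(H,p^k)$ from the top down. By induction and Lemma 4.1, we can compute

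$$f(J)=\hom(J,H)-\sum_{U'>U}c_{U'}\hom(J,U')$$

modulo $p^k$. By (1), $f(J)=\sum_\pi g(J/\pi)$, where $g$ is defined in the same way with $\mathrm{inj}$ in place of $\hom$. We have $g(U)=r_U$. By (4), we also have $g(T)\equiv0\pmod{p^k}$ whenever $T>U$.

Let $J$ be an instance for $U^c$. We may assume that no variable is pinned to two values. Form $J^+$ by adding a copy of $U$ and identifying each pinned variable with its value. By Möbius inversion over the partitions of this copy, a constant number of values of $f$ gives

$$\sum_\pi g(J^+/\pi)\pmod{p^k},$$

where $\pi$ ranges over the partitions of $J^+$ that keep the elements of $U$ apart.

Each such quotient satisfies $J^+/\pi\ge U$. Equality holds exactly when $\pi$ is the partition into fibers of a homomorphism $J^+\to U$ that is the identity on $U$. So the sum is congruent to $r_U\hom(J,U^c)$. Since $p^k\nmid r_U$, this determines $\hom(J,U^c)$ modulo $p$. ∎

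By the Chinese Remainder Theorem, it follows that every $\#_m\mathrm{CSP}(H)$ is equivalent to a computable collection of problems with constants modulo the primes dividing $m$. We now go back from primes to prime powers, and reach graphs.

**Theorem 4.3.** *For every structure $H$ and prime power $p^j$, there are an undirected graph $\Gamma$ and an integer $k$ such that $\#_{p^j}\mathrm{CSP}(H)\equiv_{\rm T}\#_{p^k}\mathrm{CSP}(\Gamma)$.*

*Proof.* Let $\mathscr T=\mathscr T(H,p^j)$. If it is empty, the problem is trivial, and a single vertex with a loop serves as $\Gamma$. Otherwise we construct $\Gamma$ so that $\#_p\mathrm{CSP}(\Gamma^c)$ is equivalent to the collection in Theorem 4.2. Then any $k$ with $p^k\nmid|\mathrm{Aut}\,\Gamma|$ works, again by Theorem 4.2.

First build a graph $B$ whose vertices are divided into *sorts*. For each $U\in\mathscr T$, there is one sort consisting of the elements of $U$. For each relation $\rho$ of $U$, there is one sort consisting of the tuples of $\rho$. For each position $i$ of $\rho$, there is a further copy of $\rho$, the sort $(\rho,i)$. Join each tuple $a\in\rho$ to its copy in $(\rho,i)$, and join that copy to the element $a_i$.

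The *sorted problem* is to count modulo $p$ the homomorphisms to $B$ from a graph in which every vertex has a prescribed sort and some vertices are pinned. It is equivalent to the collection:

- An instance for $U^c$ becomes a sorted graph if each constraint is replaced by a vertex of sort $\rho$, joined to its variables through vertices of the sorts $(\rho,i)$.
- Conversely, a connected sorted graph has no homomorphism if some edge joins two sorts that are not adjacent. Otherwise it involves only one $U$. Replace each vertex of sort $\rho$ or $(\rho,i)$ by a tuple of variables constrained by $\rho$. Edges then become identifications of variables, and pins become constants.

To obtain $\Gamma$, replace each vertex $x$ of $B$ by $p$ vertices $x^0,\dots,x^{p-1}$. Join $x^a$ to $y^b$ whenever $xy$ is an edge of $B$. For each sort $S$, add $p$ *apex* vertices, each adjacent exactly to $\{x^0:x\in S\}$.

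The sorted problem reduces to $\#_p\mathrm{CSP}(\Gamma^c)$, because a sort is enforced by an edge to a vertex pinned to an apex.

Conversely, take an instance for $\Gamma^c$. We may assume it has no loop. The $p$ apexes of a sort have the same neighbors. So the homomorphisms that send a given unpinned vertex to an apex cancel modulo $p$. We may therefore forbid apex values at all unpinned vertices, one vertex at a time.

Suppose that some unpinned vertex has no neighbor pinned to an apex. Cyclically shifting the superscript at this vertex is then a free action of $\mathbb Z_p$ on the remaining homomorphisms, so the answer is 0.

Otherwise every unpinned vertex is confined to $\{x^0:x\in S\}$ for some sort $S$, or to the empty set. Check the edges between pinned vertices, delete the vertices pinned to apexes, and drop the superscripts. What remains is an instance of the sorted problem. ∎

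## 5 Dichotomy Theorem for #CSP Modulo Powers of Two

In this section we prove the main result, Theorem 5.3. We first show that foldability decides the complexity modulo 2. Then we apply the reductions of Section 4.

**Lemma 5.1.** *If $H$ is not foldable, then $\#_2\mathrm{CSP}(H)$ is $\oplus\mathrm P$-hard.*

*Proof.* Let $(J,L,R)$ violate Definition 2.1. Define a bipartite graph $B$ whose left side is $H^L$ and whose right side is $H^R$. Join $\ell$ to $r$ if an odd number of homomorphisms $J\to H$ restrict to $\ell$ on $L$ and to $r$ on $R$. Direct all edges from left to right.

Let $X$ be a bipartite graph directed in the same way, with no isolated vertex. Take one copy of $J$ for each edge of $X$. Glue two copies along $L$ if their edges share a left vertex, and along $R$ if they share a right vertex. The number of homomorphisms from the result to $H$ is congruent to $\hom(X,B)$ modulo 2.

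Isolated vertices contribute a known factor, and digraphs not of this form have no homomorphism to $B$. So $\#_2\mathrm{CSP}(B)$ reduces to $\#_2\mathrm{CSP}(H)$.

A single edge $X$ gives $\hom(J,H)$, and a path with three edges gives $N_H(J,L,R)$. These have different parities. If $B^*$ had at most one edge, the two parities would agree. So $B^*$ has at least two edges, and Proposition B.1 applies. ∎

**Lemma 5.2.** *If $H$ is foldable, then $\#_2\mathrm{CSP}(H)$ is in $\mathrm{FP}^{\mathrm{NP}}$.*

*Proof.* Let $J$ be an instance with variable set $V$. We maintain a list of allowed values for each variable, starting with all of $H$. Let $S$ be the set of solutions that respect the lists. If it is nonempty, it is a space with types $V$.

We keep two invariants: $|S|\equiv\hom(J,H)\pmod2$, and $S$ is foldable or empty.

They hold initially. Given a network, take a copy of $J$ for each node, and identify the two copies of the variable $v$ along each edge of type $v$. Homomorphisms from the network to $S$ are exactly the solutions of this glued instance. So the congruence for $S$ is a case of the congruence for $H$.

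In each round, use the oracle to test whether $S$ is empty, and output 0 if it is. Otherwise use the oracle to find the projection $S_v$ of $S$ to each variable, and the projection $S_c$ to the scope of each constraint.

The automorphisms of the space $S$ are exactly the families

$$(\alpha_v)\in\prod_v\mathrm{Sym}(S_v)$$

that preserve every $S_c$. Imposing these conditions one at a time gives a chain of subgroups, each of bounded index in the one before. So we can compute generators of $\mathrm{Aut}\,S$ in polynomial time (Theorem A.3).

If the projection of this group to every $\mathrm{Sym}(S_v)$ has odd order, then $|\mathrm{Aut}\,S|$ is odd. By Theorem 3.1 we have $|S|=1$, and we output 1.

Otherwise some projection has even order. It has bounded size, so we can search it and find an element of $\mathrm{Aut}\,S$ of even order. A suitable power of this element is an involution $\alpha$. Replace the list of each variable $v$ by the set of fixed points of $\alpha_v$.

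The new $S$ is the set of fixed points of $\alpha$, so both invariants are preserved. At least one list has become smaller, so there are at most $|V||H|+1$ rounds. ∎

**Theorem 5.3.** *Let $H$ be a finite relational structure, and let $k\ge1$. The problem $\#_{2^k}\mathrm{CSP}(H)$ is $\oplus\mathrm P$-hard unless*

$$\big((U^c)^\sharp\big)^*\;\cong\;\big((U^c)^\flat\big)^*\qquad\text{for every }U\in\mathscr T(H,2^k),$$

*in which case it is in $\mathrm{FP}^{\mathrm{NP}}$. The condition is decidable from $H$ and $k$.*

*Proof.* By Theorem 4.2, the problem is equivalent to the collection of problems $\#_2\mathrm{CSP}(U^c)$ with $U\in\mathscr T(H,2^k)$. By Proposition 2.2, the condition says that every $U^c$ is foldable. If one of them is not, apply Lemma 5.1. If all of them are, apply Lemma 5.2. The condition involves only finitely many computable finite structures. ∎

By Toda's theorem [20], no problem in $\mathrm{FP}^{\mathrm{NP}}$ is $\oplus\mathrm P$-hard unless the polynomial hierarchy collapses. The oracle is only asked whether an instance for some $U\in\mathscr T(H,2^k)$ has a solution that respects given lists. Whenever these decision problems are in P, the algorithm runs in polynomial time.

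The theorem also describes all the binary digits of the count together.

**Corollary 5.4.** *If $H^c$ is foldable, then $\#_{2^k}\mathrm{CSP}(H)$ is in $\mathrm{FP}^{\mathrm{NP}}$ for every $k$. Otherwise it is $\oplus\mathrm P$-hard for every $k$ with $2^k\nmid|\mathrm{Aut}\,H|$.*

*Proof.* The first statement follows from Lemmas 4.1 and 5.2. In the second, $\mathscr T(H,2^k)=\{H\}$. ∎

# Appendix

## A Some Known Results

**Theorem A.1** ([18]; [3, 10] for the second part). *Let $A$ and $B$ be finite structures of the same signature.*

1. *If $\hom(J,A)=\hom(J,B)$ for all $J$, then $A\cong B$. The same holds for structures with a tuple of distinguished elements.*
2. *We have $\hom(J,A)\equiv\hom(J,B)\pmod2$ for all $J$ if and only if $A^*\cong B^*$.*

In both parts, Möbius inversion transfers the hypothesis from $\hom$ to $\mathrm{inj}$. Since $\mathrm{inj}(A,A)>0$ and $\mathrm{inj}(A^*,A^*)$ is odd, each of the two structures then embeds in the other.

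We use the following case of the theorem of Bulatov and Kazeminia, whose tractable graphs are those of Dyer and Greenhill [7].

**Theorem A.2** ([3]). *Let $\Gamma$ be a connected undirected graph, with loops allowed, that has at least two vertices and no involution. Then $\#_2\mathrm{CSP}(\Gamma)$ is $\oplus\mathrm P$-hard.*

**Theorem A.3** ([13]). *Suppose we are given generators of a permutation group, and a chain of subgroups of polynomial length. If each subgroup has a polynomial-time membership test and has bounded index in the one before, then generators of the last subgroup can be computed in polynomial time.*

## B Bipartite Graphs With Fixed Sides

**Proposition B.1.** *Let $B$ be a bipartite graph with all edges directed from left to right. If $B^*$ has at least two edges, then $\#_2\mathrm{CSP}(B)$ is $\oplus\mathrm P$-hard.*

*Proof.* We may assume $B=B^*$. At most one component is a single edge, since two such components could be exchanged. So some component $B_1$ has at least two edges. Its automorphism group as a digraph has odd order.

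By Theorem 4.2 with $p^k=2$, constants are available for $B$. For a connected instance, pin one vertex and sum over its possible values in $B_1$. This reduces $\#_2\mathrm{CSP}(B_1)$ to $\#_2\mathrm{CSP}(B)$.

Let $\Gamma$ be the undirected graph underlying $B_1$. Suppose first that $\Gamma$ has no involution. Then Theorem A.2 applies to it. The number of homomorphisms from a connected bipartite graph to $\Gamma$ is the sum of the counts for $B_1$ over the two ways of choosing its left side. So $\#_2\mathrm{CSP}(B_1)$ is $\oplus\mathrm P$-hard.

Otherwise $\Gamma$ has an involution $\alpha$, which must exchange the sides. Define a graph $\Gamma'$ on the left side, by joining $x$ and $y$ when $x$ is adjacent to $\alpha(y)$ in $\Gamma$. This graph is connected and has at least two vertices. Each of its automorphisms gives an automorphism of the digraph $B_1$, so it has no involution. Theorem A.2 applies to $\Gamma'$.

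Given a graph $X$, form its bipartite double cover and direct its edges from left to right. Homomorphisms from this cover to $B_1$ correspond to pairs of maps $f,g:X\to\Gamma'$ such that $f(u)$ is adjacent to $g(w)$ for every ordered pair of adjacent vertices $(u,w)$. Here isolated vertices of $X$ are first removed, as they contribute a known factor.

Exchanging $f$ and $g$ pairs off all these pairs, except those with $f=g$. The latter are the homomorphisms $X\to\Gamma'$. So the two counts have the same parity, and $\#_2\mathrm{CSP}(\Gamma')$ reduces to $\#_2\mathrm{CSP}(B_1)$. ∎
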